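# Few ordinary lines in the complex plane and the classification of large Sylvester–Gallai configurations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $n$ points of the complex projective plane that span $o(n^2)$ ordinary lines lie, with $o(n)$ exceptions, on a cubic curve. Together with a theorem of Cohen, this proves the conjecture that every sufficiently large complex Sylvester–Gallai configuration is a Fermat configuration.

The main tool is the local limit of the dual line arrangement at a typical crossing. We prove a rigidity theorem for these limits and deduce that they consist of parallel families. We then carry this structure through all scales.

## 1 Introduction

A line is *ordinary* for a finite point set if it contains exactly two of the points. By the Sylvester–Gallai theorem, every non-collinear real set has an ordinary line. Over $\mathbb C$ there are non-collinear sets with none, called *Sylvester–Gallai configurations*.

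Kelly [Ke] deduced from Hirzebruch's inequality [Hi] that such configurations are planar. Rank bounds for design matrices gave robust versions and an elementary proof [BDWY, DSW]. Dvir, Garg, Oliveira and Solymosi [DGOS] extended these bounds to block matrices and used them to limit the degrees of freedom of such configurations. These results do not say what the configurations are. Here we determine all the large ones.

### 1.1 Sets with few ordinary lines

**Theorem 1.1.** *For every $\epsilon>0$ there are $\delta>0$ and $n_0$ with the following property. If $n\ge n_0$ points of $\mathbb{CP}^2$ span at most $\delta n^2$ ordinary lines, then all but $\epsilon n$ of them lie on a curve of degree at most three.*

Green and Tao [GT] proved a structure theorem for real sets with $O(n)$ ordinary lines. Their proof starts from Euler's formula, which is unavailable over $\mathbb C$. Our hypothesis cannot be weakened in order of magnitude, since every set spans $O(n^2)$ lines. Our proof uses compactness and gives no explicit $\delta$ or $n_0$.

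### 1.2 Sylvester–Gallai configurations

For $k\ge3$, the *Fermat configuration* consists of the $3k$ points $(1:-\zeta:0)$, $(0:1:-\zeta)$, $(-\zeta:0:1)$ with $\zeta^k=1$. The only other known examples are those of Klein and Wiman, with 21 and 45 points. The following folklore conjecture is recorded in [Co1, Co2].

**Theorem 1.2.** *Every sufficiently large Sylvester–Gallai configuration in $\mathbb{CP}^2$ is projectively equivalent to a Fermat configuration.*

Cohen [Co2] proved that for each $d$ there is $\epsilon>0$ such that this holds for large configurations with all but $\epsilon n$ points on a curve of degree at most $d$. So Theorem 1.2 follows from Theorem 1.1.

### 1.3 The method and related work

Besides cubics, there is a second source of quadratically many collinear triples: lattice points, possibly over a number field and projected from a higher dimension. The difficulty is to exclude configurations that resemble these. At small scales their duals look like Kallenberg's line process [Ka], whose directions are diffuse. We show that a local limit with diffuse directions must be arithmetic. We then show that an arithmetic configuration has ordinary lines where its progressions end.

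Several ingredients have precedents.

- Dense local pieces of arrangements appear in [So].
- Triangular grids are used in [ES, GT].
- The recent paper [X1] finds cubics in sets with many collinear triples. It produces grids from additive labels, and it reduces to a common number field and finitely many primes. Both steps have counterparts below.
- Stationary local limits are used in [X2].
- Our rigidity proof follows the compactness method for Liouville theorems [AL].
- The model in Section 4 is in the spirit of [Hr].

We use no result from [X1] or [X2].

### 1.4 Organization

Section 2 collects tools and Section 3 constructs local limits. Section 4 treats arrangements whose relations have countably many coefficients. Section 5 shows that local limits have atomic directions. Section 6 passes from small scales to large ones, and Section 7 proves Theorem 1.1.

## 2 Preliminaries

### 2.1 Conventions

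We work with the dual arrangement of lines. A *crossing* is an ordered pair of distinct lines. Its *vertex* is their common point, and its *multiplicity* is the number of lines through that point. A *triple* consists of three distinct concurrent lines. A *curve* is a curve in the plane of lines, and a curve of degree one is a *pencil*. A *lift* of the line $q_2=sq_1+t$ is a non-zero multiple of $(1,s,t)$.

We use a countably saturated nonstandard universe, and write $\operatorname{st}$ for the standard part. We write $a\lesssim b$, $a\ll b$ or $a\sim b$ when $a/b$ is finite, infinitesimal or infinitely close to $1$. We write $a\asymp b$ when $a\lesssim b\lesssim a$, and call the classes of $\asymp$ *magnitudes*.

Given an infinite $m$, lines carry Loeb counting measure normalized by $m$. Crossings, and triples of finite multiplicity, are normalized by $m^2$. Internal finite-to-one maps preserve null sets in both directions. *Typical* means outside the countably many null sets under discussion. We often prove an almost-everywhere statement by finding a positive-measure instance inside every set of positive measure.

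Fubini's theorem gives the following fact, which we call **independence**. Suppose $\phi(x)$ and $\psi(y)$ are equivalent, under $=$, $\sim$ or $\asymp$, on some set of pairs $(x,y)$. Then for almost every such pair the common class is one of countably many classes that have positive measure on both sides.

### 2.2 Quoted results

**(T1)** [To, Za] There are $O((MN)^{2/3}+M+N)$ incidences between $M$ points and $N$ complex lines. Consequently $O(N^2/K)$ crossings have multiplicity between $K$ and $N/K$. We call this consequence, and its dual in any dimension, *Beck's bound*.

**(T2)** [El], and [Mu] over $\mathbb C$. Suppose $|A|,|B|\lesssim m$, and $\gtrsim m$ lines each contain $\gtrsim m$ points of $A\times B$. Then $\gtrsim m$ of these lines are parallel or concurrent.

**(T3)** [ST] If $A\subset\mathbb C$ has size $m$ and $c>0$, then $O_c(m)$ Möbius maps $g$ satisfy $|gA\cap A|\ge cm$.

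**(T4)** [BDWY, DGOS] Suppose $N$ vectors satisfy three-term relations with non-zero coefficients. If each vector is in at least $cN$ relations and each pair in at most $K$, then their span has dimension $O(K/c)$.

**(T5)** (Balog–Szemerédi–Gowers and Freiman, see [TV].) Suppose $\gtrsim m^2$ solutions of $x+y+z=0$ are given in three sets of size $\lesssim m$. Then $\gtrsim m^2$ of them lie in three subsets with bounded doubling. In a torsion-free group, these subsets can be taken inside translates of one generalized arithmetic progression of finite rank and size $\asymp m$. After splitting the subsets, we may assume that all its sides are infinite and all its standard dilates are proper. We call this a *progression*.

**(T6)** [CS] Among $N$ points of the Riemann sphere, $O_k(N)$ pairs lie together in a disc containing at most $k$ of the points.

**Claim 2.1.** *Let $B$ be an internal set of $\lesssim m$ lines, and let $c>0$ be standard. Call a line $w$ rich if lines of $B$ of measure at least $c$ meet $w$ at vertices of $B$ of finite multiplicity. Then every internal set of rich lines has at most $Cm$ elements, for a standard $C$ depending only on $c$ and $|B|/m$.*

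*Proof.* For each rich $w$ there is a finite dyadic $k$ such that $\Omega(mk^{-1/2})$ lines meet $w$ at vertices of multiplicity between $k$ and $2k$. So $w$ contains $\Omega(mk^{-3/2})$ of the $O(m^2k^{-3})$ such vertices. By (T1), there are $O(mk^{-3/2})$ such $w$. Now sum over $k$. ∎

### 2.3 Grids

**Definition 2.2.** A *grid* consists of distinct lines $x_i,y_j,z_k$, with $|i|,|j|,|k|\le10$, that form a triple whenever $i+j+k=0$. We require them to be smooth points of a reduced cubic. We also require each *row* $(x_i)$, $(y_j)$, $(z_k)$ to be an arithmetic progression on one component, for the group law of the cubic. The *center* is $(x_0,y_0,z_0)$.

If the cubic is reducible, each row is an orbit of a Möbius map of its component. The row determines this map, and its fixed points are the singular points on that component. If the cubic consists of three pencils with a common member $u$, there are lifts with
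$$\hat x_i=\hat x+iu,\qquad \hat y_j=\hat y+ju,\qquad \hat z_k=\hat z+ku,\qquad \hat x+\hat y+\hat z=0. \tag{1}$$
We call such grids *additive*.

**Claim 2.3.** *Fix $\eta,K$ and let $N$ be large. Suppose three disjoint sets of at most $N$ lines carry labels in a torsion-free abelian group, each label being used at most $K$ times. Let $E$ be a set of $\eta N^2$ triples, with one line from each set and label sum zero. Suppose differently labelled triples have different vertices. Then $E$ contains a grid whose rows have labels in non-constant arithmetic progression.*

*Proof.* Keep one random line for each label in each set. By (T5) and the multidimensional Szemerédi theorem [FK], we find the required pattern with indices up to $1000$.

Regard the lines as points. Take three consecutive points from each row, with lowest indices summing to $-3$. These nine points are the intersection of two triples of lines, so a cubic through eight of them contains the ninth. Take a cubic through the nine central points and $x_2$. Repeating this step, as in [GT], puts the whole pattern on it. The cubic is reduced, because most of the collinear triples do not lie on a linear component.

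Pass to a translated subgrid that avoids the singular points and the triples lying on a linear component. Each triple then meets each component in as many points as its degree. This forces each row to stay on one component. The group law then makes the rows progressions. ∎

## 3 Local limits

### 3.1 Windows

**Definition 3.1.** A *window* consists of an internal set of lines, a standard open set $D\subset\mathbb C^2$, and an infinite $m$. We require that $\lesssim m$ lines meet each compact subset of $D$, and that almost every crossing in $D$ lie on a third line.

Standard parts give a measure $\mu$ on lines and a crossing measure $\nu$ on $D$. In a window, slopes and positions mean standard parts unless we say "exact". We use the following terms.

- Two lines are *transversal* if their slopes differ.
- A *bundle* is an atom of $\mu$.
- A crossing is *separated* if it has finite multiplicity and extends to a triple with three slopes.
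- A crossing is *good* if its position is neither an atom of $\nu$ nor on a bundle.
- A window is *clean* if $D=\mathbb C^2$ and almost every crossing has finite multiplicity, with distinct slopes for all lines through its vertex.

Almost every good crossing has finite multiplicity, by Beck's bound. Its lines also have distinct slopes, because pairs with equal standard part are null outside bundles. Conversely, almost every separated crossing is good or lies at an atom of $\nu$. Indeed, on a bundle its position is determined by each of two of its lines, and independence applies.

Let $V(c,r)$ count the crossings within distance $r$ of a crossing $c$, and let $N(c,r)$ count the lines. The *density* of a set of crossings in a ball is its proportion among all crossings there. The Besicovitch covering theorem, applied to internal approximations, gives two facts.

**(D1)** At almost every crossing $c$ of a measurable set $F$, the density of $F$ is bounded below by a positive standard constant in all small balls centered at $c$. The same holds among the crossings on either line of $c$, in discs centered at $c$.

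**(D2)** If $F_j$ decreases to a null set, then at almost every $c$ the supremum of the density of $F_j$ over these balls tends to zero.

The *picture* at $(c,r)$ is obtained by dilating $B(c,r)$ to the unit ball and normalizing by $V(c,r)$. A *mark* is an internal function on crossings with values in a compact metric space. The pair of slopes is always among the marks. A picture is *flat* if the marks are independent of the position.

**Lemma 3.2.** *In a locally finite flat picture with at least three slopes, $\nu$ is Haar measure on a coset $G$ of $\Lambda^2$, in suitable linear coordinates. Here $\Lambda$ is a closed subgroup of $\mathbb C$. For almost every slope, the lines of that slope are Haar distributed among those meeting $G$.*

*If $\Lambda\cong\mathbb R\times\mathbb Z$ there are exactly three slopes. If there are infinitely many slopes, then $\Lambda$ is $0$, a real line, or $\mathbb C$.*

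*Proof.* Disintegrate $\mu$ by slope. For almost all $s\ne s'$, the crossing measure of $\mu_s$ and $\mu_{s'}$ is proportional to $\nu$. Take three such slopes, given by the forms $q_1,q_2,q_1+q_2$.

For $\mu_1$-almost every $a$, the measure $\mu_3$ is a fixed multiple of $\mu_2(\cdot-a)$, and symmetrically. So the three measures are multiples of translates of one another, up to sign. Each is invariant under differences of points of its support, so each is Haar measure on a coset of $\Lambda$.

Any further form $q_1+aq_2$ must satisfy $a\Lambda=(a-1)\Lambda=\Lambda$. This gives the last two assertions. ∎

### 3.2 Regularity at all scales

Fix finitely many shifted dyadic grids such that every ball lies in a cube of comparable size. Let $f$ be a bounded real function of the marks, and let $f_Q$ be its average on a cube $Q$. Put
$$\operatorname{var}_L(Q)=\sum_{Q'}\#(Q')\,(f_{Q'}-f_Q)^2,$$
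where $Q'$ runs over the descendants at depth $L$ and $\#$ counts crossings. Martingale orthogonality gives, on compact subsets of $D$,
$$\sum_Q\operatorname{var}_L(Q)=O(Lm^2). \tag{2}$$

Call $(c,r)$ *$(L,\eta)$-rough* if some cube with side between $2^{-L}r$ and $2^Lr$, within distance $2^Lr$ of $c$, has $\operatorname{var}_L\ge\eta V(c,r)$. A locally finite picture is flat if it is not rough for any standard $L,\eta$ and any $f$ in a countable dense family.

**Theorem 3.3.** *For almost every separated crossing $c$, the following hold at infinitesimal radii.*

*(a) $V(c,2r)\lesssim V(c,r)$ and $N(c,r)\asymp V(c,r)^{1/2}$, uniformly in $r$.*

*(b) For each $f,L,\eta$, only finitely many dyadic radii are rough.*

*(c) There is a standard $L$ such that $V(c,2^Lr)\ge2V(c,r)$, except when $V(c,r)$ lies in one of finitely many dyadic ranges.*

*Proof.* A cube $Q$ makes only $O_{L,\eta}(\operatorname{var}_L(Q))$ pairs $(c,r)$ rough. So (b) follows from (2).

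Let $F$ be an internal set of crossings, in a compact subset of $D$, that have multiplicity at most $1/\epsilon$ and extend to triples with angles at least $\epsilon$. Let $E\subset F$ consist of the crossings where both bounds in (D1) are at least $\epsilon$. It suffices to treat $E$.

For $c\in E$, there are three small, separated sets of slopes that carry $\gtrsim V(c,r)$ triples in $B(c,r)$. Two of them therefore contain $\gtrsim V(c,r)^{1/2}$ lines each. Every line meeting the ball crosses one of these two families entirely within $B(c,Cr)$. Thus
$$N(c,r)\,V(c,r)^{1/2}\lesssim V(c,Cr). \tag{3}$$
So only doubling remains to be proved in (a).

For a dyadic cube $Q$ meeting $E$, put $w(Q)=\#(3Q)$. Call $Q$ *irregular* if it has a child $Q'$ meeting $E$ with $w(Q')<w(Q)/C_0$, where $C_0$ is a large absolute constant. We claim that
$$\sum_{Q\text{ irregular}}w(Q)\lesssim m^2. \tag{4}$$
This implies (a), because children that are lighter by a factor $K\ge C_0$ then contain $O(m^2/K)$ crossings in total.

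Suppose (4) fails. Choose an irregular cube with probability proportional to $w$. Almost surely it is infinitesimal and has three further properties.

- Its ancestors at finite height have weight $\lesssim w(Q)$. Otherwise some such ancestor is irregular and infinitely heavier, and each cube has boundedly many descendants at a given depth.
- Its weight is infinite. Indeed, $3Q$ contains two vertices at distance comparable to its side. A crossing sees only boundedly many such distance scales among its $K$ nearest crossings.
- Its picture is flat, by (2). It is locally finite by (3).

Let $G$ be as in Lemma 3.2. We first exclude non-trivial discrete $G$.

Take an atom containing a positive measure of $F$, and a point $o$ infinitely near it. For each crossing of $F$, two lines of its triple have distance from $o$ comparable to that of the vertex. By independence, this distance has atomic magnitude.

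Apply this with $o$ equal to each of two typical crossings in the atom. In the picture at their mutual distance, both lie in the support. That picture has finite mass, comparable to $w(Q)$, so Lemma 3.2 shows that it is not flat. We can therefore charge $Q$ to a smaller cube with $\operatorname{var}_L\ge\eta w(Q)$. Since $G$ is unbounded, the mass doubles within finitely many levels above $Q$. Fixing the constants on an event of positive probability, each cube is charged boundedly often. This contradicts (2).

In the remaining cases, take $c=(x,y)\in E$ in the light child. We show that $c\in G$. Consider a disc on $x$, centered at $c$, that is crossed by a positive measure of lines. By the definition of $E$, a positive measure of these lines are matched on $x$ with lines of another slope. So a positive measure of them cross $x$ in $G$. The same holds for $y$.

- If $G$ is a point, both $x$ and $y$ pass through it.
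- If $\Lambda$ is a real line, both $x$ and $y$ meet the real plane $G$ in real lines, so they cross in $G$.
- If $\Lambda=\mathbb C$, there is nothing to prove.
- If $\Lambda\cong\mathbb R\times\mathbb Z$, both lines have real slope. Modulo the identity component of $\Lambda^2$, the support of $\mu$ becomes the triangular lattice arrangement. Along each of $x$ and $y$, a nearest transversal intersection with this arrangement is a lattice point. This is impossible if $c$ is interior to an edge. If $c$ is interior to a triangle, it forces two barycentric coordinates to be at least $1/2$, which is also impossible.

So $c\in G$. Haar measure on a closed subgroup of $\mathbb R^4$ is doubling with an absolute constant. This contradicts irregularity and proves (a).

For (c), crossings with a fixed doubling constant have density bounded below around $c$, by (D1). So $B(c,r)$ contains one at a distance $r'$ with $V(c,r')\asymp V(c,r)$. The picture at $(c,r')$ has mass near two distinct points, with uniform bounds. If it were flat, it would have infinite mass. By saturation there are standard $L,\eta$ such that $V(c,2^Lr')\ge2V(c,r)$, unless $r'$ is rough for one of finitely many $f$. Now apply (b). ∎

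**Corollary 3.4.** *Every positive-measure set of separated crossings has a positive-measure subset that is good in some dilate of the window.*

*Proof.* We may assume that the set lies at an atom. On a positive-measure subset, the growth in (c) holds whenever $m^2\lesssim V\le m^2/K$, for one large standard $K$. Take a typical $c$ in this subset, and $r$ with $m^2\lesssim V(c,2r)\le m^2/K$. In the picture at $(c,r)$, the subset has positive measure in the unit ball, and none of it there lies at an atom. ∎

### 3.3 The limit arrangement

Let $c$ be a typical good crossing, or a typical crossing of a clean window. If $r$ is infinitesimal and $V(c,r)$ is infinite, the picture at $(c,r)$ is a window. We call it a *subwindow*. By (D2), almost all of its crossings are typical for the original window. It is clean: a good crossing has positive distance from any finite union of bundles and atoms, and (D2) handles the rest.

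Now take $\rho$ with $V(c,\rho)$ finite and sufficiently large. By Theorem 3.3, the magnitude of $\rho$ is well defined. The standard part of the picture at $(c,\rho)$ is an infinite, locally finite arrangement $\Omega(c)$, which we call the *local limit*. All of its crossings come from typical crossings. Hence at least three slopes occur at each vertex. Densities in $\Omega(c)$ refer to large balls.

**Claim 3.5.** *For a bounded measurable function of crossings, the averages over large balls of a typical local limit converge. They have the same limit on sub-balls of comparable size.*

*Proof.* For internal functions, use the martingale upcrossing inequality and Theorem 3.3(b). The general case follows by approximation and (D2). ∎

In particular, the marks have a limiting *law*. Averaging these laws over the crossings at a given position recovers the conditional law of the marks at that position.

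Lines of $\Omega$ with the same standard part will be counted once. This changes the averages only by a measurable positive weight.

For infinite $R$, the dilate of ${}^*\Omega$ by $1/R$ is a clean flat window, which we call a *blow-down*. By (D2), any measurable quantity that is almost surely finite is bounded on most crossings of $\Omega$. Thus, at almost every crossing of a blow-down, the local limit has the same law of marks as $\Omega$. Moreover, passing to that local limit merges no lines and no vertices.

## 4 Linear arrangements

Call a clean window *linear* if there are lifts, internal on countably many pieces, and a set $X$ of lines with the following properties.

- $X$ has positive measure and is not concentrated on one slope.
- Almost every triple containing a line of $X$ satisfies $a\hat x+b\hat y+c\hat z=0$, with $(a:b:c)$ in a fixed countable set.

Let $Q$ be a progression with generators $e_i$ and sides $N_i$. Its *hull* $H$ consists of the sums $\sum n_ie_i$ in which $n_i\lesssim N_i$ has standard denominator. The numbers $\operatorname{st}(n_i/N_i)$ are the *real coordinates*. Suppose lifts in cosets of $H$ have been scaled to have size $\asymp1$. Then standard parts define a real-linear map $\pi:\mathbb R^d\to\mathbb C^3$. Put $e=(0,0,1)$.

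**Theorem 4.1.** *In a linear window, after rescaling on each piece, almost all lifts lie in countably many cosets of one hull. The map $\pi$ is injective with image in $\mathbb Ce$. In particular, $d\le2$ and the slopes are atomic.*

### 4.1 The model

Two progressions with translates meeting in positive measure have the same hull. Indeed, each is covered by finitely many translates of a dilate of the other. The pigeonhole principle applied to $h,2h,3h,\dots$ then gives the inclusion of hulls.

By (T5), almost every triple containing a line of $X$ belongs to a piece on which $a\hat x,b\hat y,c\hat z$ lie in translates of a progression. These pieces are connected through $X$. After rescaling the lifts, all hulls equal one hull $H$. Lifts in a separated triple then have comparable size, once we know that the coefficients are standard. We check this next.

The coefficient ratios lie in $K=\{a:aH\subset H\}$. This is a field, since multiplication preserves cardinality and commensurable progressions have the same hull. In the basis $e_i$, an element of $K$ acts by a matrix with standard denominators. This matrix is bounded after rescaling by the $N_i$. So its characteristic polynomial has standard rational coefficients. Hence $K$ is a standard number field, and $\mathbb R^d$ is a free $K\otimes\mathbb R$-module.

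Fix an archimedean place $v$ of $K$. Choose a $K$-linear complement to $H$ in the span of the lifts. Combine the component in this complement with the $v$-component of the real coordinates. This gives a $K$-linear map $\Psi$ to a normed $K_v$-space, bounded on each piece.

For almost every pair, $\Psi\hat x$ and $\Psi\hat y$ are independent, because real coordinates are absolutely continuous. The only possible exception is that both lifts lie in $H$ and $d=[K:\mathbb Q]$. But then the lifts would be proportional.

**Claim 4.2.** *Let $Q'$ be a linear image of a box of bounded rank with infinite sides. For every $\eta>0$ there is $M$ with the following property. If $|Q'|/M$ lines through the origin cover a proportion $\eta$ of a translate of $Q'$, then that translate lies in one line through the origin.*

*Proof.* This is clear if $Q'$ is collinear. Otherwise no line contains a positive proportion of $Q'$. Half of the covered points $p$ lie on lines through the origin that contain at least $\eta M/2$ points of the translate. Translating these lines by $h\in Q'$ gives $\eta|Q'|^2/2$ pairs $(h,h+p)$ on equally rich lines, in a set of size $O(|Q'|)$. For large $M$ this contradicts Beck's bound. ∎

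### 4.2 Proof of Theorem 4.1

Suppose the assertion about $\pi$ fails. The map $\pi$ vanishes at every place except the given embedding of $K$. So there is $\tau\ne0$, supported at one place $v$, with $\pi\tau=0$ or $\pi\tau\notin\mathbb Ce$. Choose a lattice vector $u\in H$ with real coordinate $\tau$, divisible by an infinite factorial.

We identify lines with their lifts. Choose the sign of $\tau$ suitably, and take $x\in X$ not parallel to $\pi\tau$. We obtain a positive-measure set $E$ of pairs $(x,y)$ such that, for all standard rational $T\ge0$:

- the lines $x$ and $y+Tu$ cross transversally in a fixed ball;
- the distance from $\Psi(y+Tu)$ to $K_v\Psi x$ is bounded below.

Say that $\lambda\in K$ is a *hit at time $T$* if $\lambda x+y+Tu$ is a $K$-multiple of a lift. Then $\lambda=0$ is a hit at time $0$. Almost surely, every hit comes with a second hit at the same time, supplied by a third line through the vertex.

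**Step 1: only finitely many $\lambda$ hit in a bounded time interval.** Let $W$ be the set of typical lines meeting the fixed ball. Put
$$W_C=\{[w+cu]:\ w\in W,\ c\in K,\ |c|_v\le C\|\Psi w\|\}.$$
We show that $W_C$ has finite measure.

Each $w\in W$ is crossed, in a larger fixed ball, by lines of $X$ of measure bounded below. Let $B$ be a finite union of pieces containing all but a much smaller measure of the lines meeting that ball. Then there are $\Omega(m)$ disjoint pairs $x',z'\in B$ with $w=ax'+bz'$.

In each pair, one coefficient, say $a$, has $|a|_v\ge c_0\|\Psi w\|$. Therefore
$$w+cu=a\big(x'+(c/a)u\big)+bz',$$
and both vectors on the right lie in a fixed enlargement $B+C'Q$. By Beck's bound, these new vertices almost surely have finite multiplicity there. Otherwise the two cosets would lie in one pencil, and the original crossings would have infinite multiplicity. So Claim 2.1 bounds the measure of $W_C$.

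If $w=b(\lambda x+y+Tu)$ is a lift, then $|b|_v\le C\|\Psi w\|$. Hence $[\lambda x+y]\in W_{CT}$. By Beck's bound, only finitely many lines of this set pass through a typical vertex.

**Step 2: almost every pair has a unit time interval without hits.** Suppose not. For a positive measure of pairs and every integer $T\ge0$, the vertex of $x$ and $y+Tu$ then lies on another line of one fixed set $W_C$. For fixed $x$, the images of these vectors $y+Tu$ in $\mathbb C^3/\mathbb Cx$ therefore lie on $O(m)$ lines through the origin.

For $T\le N$, these vectors form a positive proportion, independent of $N$, of a translate of a set $Q_N$. Here $Q_N$ has size $\Theta(Nm)$, and is the image of a box of rank $d+1$ with infinite sides.

Apply Claim 4.2 to $Q_N-Q_N$. It shows that, for most $x$, this set contains $o(N)$ multiples of $x$ as $N\to\infty$. So the image of $Q_N$ modulo $x$ has size much larger than $m$. A second application of the claim puts the image of our translate on one line through the origin. Then all the lines $y$ cross $x$ at one point, contrary to finite multiplicity.

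**Step 3: counting last hits.** Restrict $E$ so that there are no hits in $(T_0,T_0+1]$, and all earlier hits belong to a fixed finite set $F\subset K$.

Let $M$ be standard. Call a vector $p$ an *end* if it is a $K$-multiple of a lift, while none of $p+ju/M$, for $1\le j\le M$, is. The translates of the set of ends by $ju/M$, for $0\le j<M$, are disjoint. So ends have measure $O(1/M)$ in any fixed enlargement of a piece.

For $(x,y)\in E$, take the last time $T\in M^{-1}\mathbb Z\cap[0,T_0]$ with a hit. There are two hits $\lambda\ne\lambda'$ at that time. Both $\lambda x+y+Tu$ and $\lambda'x+y+Tu$ are ends, and together they determine $(x,y)$. Thus $E$ has measure
$$O\big((MT_0+1)\,|F|^2M^{-2}\big).$$
Letting $M\to\infty$ gives a contradiction. ∎

**Corollary 4.3.** *Suppose almost all of $m$ lines lie in countably many exact parallel classes, at least two of which have positive measure. Then a positive measure of non-parallel pairs lie on no third line.*

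*Proof.* Otherwise the lifts $(1,s,t)$ satisfy relations with countably many coefficients. Repeat the proof with "non-parallel" in place of "transversal". The hull lies in $\mathbb Ce$, so the shifts preserve slopes. Take any $\tau\ne0$ at one place, and let $W$ be the set of all lines. The fixed ball was needed only to give $W$ finite measure and to make its lines uniformly rich. Both hold here. ∎

## 5 The directions of a local limit

**Theorem 5.1.** *In a typical local limit the law of slopes is atomic. Every line is exactly parallel to a set of lines of positive lower density.*

The second sentence follows from the first by (D1) and (D2).

Suppose the first sentence fails. All local limits in this section have one fixed law of slopes with a diffuse part. Call a line *atomic* if its slope is an atom of this law, and *diffuse* otherwise. We choose coordinates so that slopes are almost surely finite.

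By Lemma 3.2 and Theorem 3.3, the support $G$ of a blow-down is $\mathbb C^2$ or a totally real plane, and it contains the origin. By (D2), almost every atomic line of the blow-down has exactly the slope of its atom. So (T2) gives:

> $(*)$ Almost no triple has exactly one diffuse line.

Indeed, the diffuse lines in such triples would include a positive measure that are parallel or concurrent.

### 5.1 Closed sets and mixing

Call a set $I$ of lines *closed* if, at almost every crossing of two lines of $I$, all lines through the vertex belong to $I$.

**Claim 5.2.** *There is $\delta_0>0$, depending only on the law of slopes, with the following property. In a blow-down, a closed set that contains a proportion $1-\delta_0$ of the lines meeting the unit ball is conull.*

*Proof.* A vertex on a line outside $I$ has at most one line in $I$, and so at least two outside. Hence the crossings of $I$ with $I^c$ are bounded by a constant times those of $I^c$ with itself.

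For a ball $B$ centered on $G$, let $a(B)$ be the proportion of lines meeting $B$ that are outside $I$. Let $a'(B)$ be the same quantity with any one fixed slope omitted from $I^c$. Since lines of equal slope do not cross, we get
$$a(B)\le C\,a(CB)\,a'(CB).$$
If $\delta_0$ is small, iteration shows that $a$ decays faster than every power of the radius near the origin. So $I^c$ is null there.

Suppose there is a largest open ball about the origin in which $I^c$ is null. Near a boundary point, lines of $I^c$ have slopes close to the tangent slope. Omitting that slope makes $a'$ arbitrarily small. The inequality again makes $I^c$ null near this point. By compactness, this contradicts maximality. ∎

Say that a set of lines *generates* every line through two of its vertices, and iterate this operation. The resulting set is closed.

Start with the lines meeting a ball of infinite radius in ${}^*\Omega$. Claim 5.2 and internal induction show that the generated set has proportion at least $1-\delta_0$ in every larger dyadic ball. The same then holds for some finite starting radius, and the generated set is conull in every blow-down.

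By (D1), each line of $\Omega$ has a positive measure of crossings of bounded multiplicity in a blow-down. So it passes through two vertices of any conull set. Consequently **$\Omega$ is generated by finitely many lines**.

**Claim 5.3.** *Give the lines of a blow-down any internal marks. At almost every crossing $c$, with position $q$, the diffuse lines of $\Omega(c)$ have the same law of marks as the diffuse lines through $q$.*

*Proof.* Fix a bounded real function of the mark. Let $F_c(s)$ and $F_q(s)$ be its two conditional means, given the slope.

Given their position and slopes, the marks of two transversal lines are independent. This also holds in the flat blow-down of $\Omega(c)$. Averaging the local laws therefore gives
$$\mathbb E[F_c(s)\mid q]=F_q(s),\qquad \mathbb E[F_c(s)F_c(s')\mid q]=F_q(s)F_q(s')\quad(s\ne s').$$
The diagonal is null for the diffuse part of the law. Thus the integral of $F_c$ over any set of diffuse slopes has conditional variance zero. ∎

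### 5.2 Rigidity

For a triple with slopes $s_1,s_2,s_3$, put $\lambda_1=s_2-s_3$, and cyclically. A *solution* is a function $f$ on $\Omega$ with $\sum\lambda_if(x_i)=0$ for every triple. The functions $1,s,t$ are solutions. By finite generation, the solutions form a finite-dimensional space.

Consider typical local limits with independent solutions
$$v=(v_0,v_1,\dots,v_k),\qquad v_0=1,\quad v_1=s,$$
that are standard parts of almost everywhere finite internal functions of lines. We treat $v$ as a mark. It is independent of position in a blow-down. By (D1), the value of $v$ on every line lies in the support of its law. By $(*)$, its values on diffuse lines span $\mathbb C^{k+1}$.

The number $k$ is bounded in terms of the law of slopes. To see this, take any proportion $\delta_0$ of the lines meeting the unit ball of a blow-down. They belong to $\Omega(m^2)$ triples of bounded multiplicity in a fixed larger ball. Delete lines of small degree and apply (T4). This puts a fixed proportion of the chosen lines in a subspace of bounded dimension. Repeating, we put a proportion $1-\delta_0$ in such a subspace, and then almost all lines by Claim 5.2.

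From now on, take $k$ maximal.

**Claim 5.4.** *If a cubic form $\Phi=v_0^2L_0(v)+v_0v_1L_1(v)+v_1^2L_2(v)$, with $L_i$ linear, vanishes on $\Omega$, then $\Phi=0$.*

*Proof.* This is clear for $k=1$. Let $k\ge2$ and work in a blow-down.

*The lines with $v$ finite and $|t|\le C\|v\|$ have finite measure.* Take $M$ large. On any line $x$, lines with $\|v\|>M$ account for few crossings. So a fixed proportion of the crossings on $x$ come from lines $y$ with $\|v_y\|\le M$ that have a further line $z$ with $\|v_z\|\le M$. By flatness, this remains true for almost every $v_x$, on average over $t_x$, when we require $|t_y|\le1$.

Write $z=(1-b)y+bx$. If $\|v_x\|\ge2M$, then $|b|\le4M/\|v_x\|$, so $t_z$ is bounded. Thus a fixed proportion of the lines in question are rich for a fixed set of finite measure. Apply Claim 2.1.

*Typical planes are finite.* Take typical diffuse lines $x,y$, and a typical line $w$ with $v_x,v_y,v_w$ independent. Regard lines as points with coordinates $(v,t)$. Let $T$ consist of the lines with finite $v$ in the plane spanned by $x,y,w$.

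On this plane, $t$ is a bounded linear function of $v$. So $T$ lies in one of the sets of finite measure above. The plane itself is null, since $t$ is diffuse given $v$. Project from $x$ and apply Beck's bound. It shows that $T$ meets $x$ in finitely many vertices. These are typical, so $T$ is finite.

Passing between non-collinear triples of $T$ is finite-to-one, so all pairs in $T$ are typical. In coordinates $(s,\alpha)$ on the plane, we conclude:

- every non-vertical line through two points of $T$ contains a third;
- two points of $T$ on one vertical line are atomic;
- $(*)$ holds in $T$.

*The form vanishes on this plane.* Otherwise $T$ lies on a curve $A(s)+\alpha B(s)=0$, with $\deg A\le3$ and $\deg B\le2$. This curve consists of vertical lines and at most one rational graph. There are three cases.

1. The graph is an irreducible singular cubic. In its group, $T\setminus\{a\}$ is invariant under $b\mapsto-a-b$, for each $a\in T$. In the additive case, summing gives $(|T|-3)a=-2\sum_T b$. In the multiplicative case it gives $a^3-(\sum_T b)a^2+(\sum_T b^{-1})a-1=0$. Either way $|T|\le3$, which is impossible.

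2. The graph is a conic. Let $T_2$ be the points on the vertical component and $T_1$ the others. Then $|T_1|\ge3$, no point of $T_2$ lies on the conic, and projection from a point of $T_1$ gives $|T_2|=|T_1|-1$. Each point of $T_2$ induces an involution of $T_1$. Composing these shows that $T_1$ is a coset of a finite cyclic group. Sums of distinct elements then take $|T_1|$ values, a contradiction.

3. The curve consists of lines, at most one of them non-vertical. Every other non-vertical connecting line contains one point from each of three components, away from their intersections. So the components carry a Latin square, of order at least two because $T$ is not collinear. The two vertical classes are atomic, and $(*)$ makes the third atomic. But $x$ is diffuse.

Hence the trilinear form of $\Phi$ satisfies $\Phi(v_x,v_y,\cdot)=0$ for almost all diffuse $x,y$. These vectors span, so $\Phi=0$. ∎

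**Lemma 5.5.** *The lines of $\Omega$ have lifts for which all coefficient ratios lie in a number field.*

*Proof.* The coordinates generate a finitely generated field. Let $\partial$ be a derivation of it. On the line $x$, define the affine function $\xi_x(q)=\partial t_x+q_1\partial s_x$. At the vertex $q$ of any triple,
$$\sum\lambda_i\xi_{x_i}(q)=0. \tag{5}$$
Let $D_1$ be the space of families $f_0+q_1f_1+q_2f_2$, where the $f_i$ are solutions. These also satisfy (5). We show that $\xi\in D_1$.

Work in a blow-down, and write a family as $f+q_1g$. Let $\mathcal E$ be the infimum, over $\xi+{}^*D_1$, of the $(1-\delta_0)$-quantile of $|f|+|g|$ among lines meeting the unit ball.

Suppose $\mathcal E>0$. Choose a representative within a factor two of the infimum, and divide it by $\mathcal E$. The lines with finite $f,g$ form a closed set, by (5). By Claim 5.2, this set is conull.

At a typical crossing with position $q$, the function $\operatorname{st}(f+q_1g)$ is a solution on the local limit. By maximality of $k$, it is linear in $v$. Claim 5.3 now gives a measurable $C:G\to\mathbb C^{k+1}$ with
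$$\operatorname{st}(f_x+q_1g_x)=C(q)\cdot v_x \tag{6}$$
for almost every diffuse $x$ and almost every $q\in x\cap G$. By $(*)$ and (5), the same holds for atomic lines.

So, for almost every $v$, the function $C\cdot v$ is affine along lines of slope $v_1$. Take a minimal linear relation among typical diffuse values of $v$. Second differences along all but one of their directions eliminate all but one term. The remaining term satisfies Fréchet's difference equation across its own direction, so it is a polynomial. Thus $C$ is a polynomial in the real coordinates of $G$.

If $G$ is totally real, extend $C$ holomorphically. If $G=\mathbb C^2$, then (6) gives
$$\bar\partial_1C\cdot v+\bar s\,\bar\partial_2C\cdot v=0.$$
If $C$ is not holomorphic, there is therefore a non-zero solution $\phi$, linear in $v$, such that $\phi\bar s$ is also linear in $v$. On each triple, $(\lambda_i\phi_i)$ is then proportional to $(\bar\lambda_i)$. So $\phi$ is unique up to a scalar, and $\phi\bar t$ is a solution too. Comparing mixed derivatives gives
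$$C(q)\cdot v=\beta(q)\,\phi\,(\bar q_2-\bar s\bar q_1)+C'(q)\cdot v,$$
with $\beta$ and $C'$ holomorphic. In the other cases put $\beta=0$ and $C'=C$.

Now apply $(\partial_1+s\partial_2)^2$ to (6). This produces cubic forms as in Claim 5.4, which must vanish identically. It follows that $\beta$ and $C'_j$, for $j\ge2$, are affine. It also follows that $(C'_0,C'_1)$ is affine plus a linear function times $(q_2,-q_1)$.

Since $q_2-sq_1=t$ on each line, the right side of (6) comes from $D_1$. Subtracting it makes the quantile infinitesimal. This contradicts the choice of the representative.

Hence $\mathcal E=0$. So $\xi$ agrees with an element of ${}^*D_1$ on a proportion $1-\delta_0$ of the lines meeting the unit ball. The set of agreement is preserved by generation. It is therefore conull, and it contains every line of $\Omega$. As $D_1$ is finite-dimensional, $\xi\in D_1$.

In particular, $\partial s=f_1+sf_2$ for solutions $f_1,f_2$. Differentiating $\sum\lambda_i=\sum\lambda_is_i=0$ shows that $\partial\log\lambda_i+f_2(x_i)$ is constant on each triple.

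Choose a spanning tree of the graph of non-parallel pairs, and a triple for each edge. Scale the lifts so that the two coefficients corresponding to each edge are equal. Then every derivation kills every coefficient ratio. So the ratios are algebraic elements of a finitely generated field. ∎

### 5.3 Proof of Theorem 5.1

By Lemma 5.5, evaluation of solutions represents the lines by vectors $p_x\in K^r$, where $K$ is a number field. These vectors satisfy the same three-term relations as the lifts.

The lemma applies to almost every local limit of a blow-down. Up to linear maps and scalars, there are only countably many possibilities for the vectors of a given number of nearest lines. Replace $\Omega$ by a typical one of these local limits, and blow down again. By (D2), almost every crossing now has a *frame*. This is a basis in which all lines of its local limit have standard vectors.

Among all subwindows and all internal subspaces $U\subset{}^*K^r$ containing a positive measure of diffuse lines, choose a pair with $\dim U$ minimal. Keep only the lines in $U$. They form a clean window.

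By minimality, proper subspaces of $U$ contain a null set of diffuse lines in every further subwindow. By saturation, they have diffuse density zero in typical local limits. This has the following consequence, in the window and in all its subwindows.

> $(**)$ Suppose a measurable function of lines is constant, in almost every local limit, outside finitely many proper subspaces. Then it is almost everywhere constant on the diffuse lines.

Indeed, diffuse pairs with different values have density zero in local limits, so they are null by (D1). And almost all diffuse pairs are transversal.

**Nonstandard primes.** Fix a typical crossing $c$ on a diffuse line. Let $\mathfrak p$ be a nonstandard prime of ${}^*K$, and let $\|\cdot\|$ be the $\mathfrak p$-adic maximum norm in the frame of $c$. Let $h$ be a functional of norm one.

In any frame, independent standard vectors remain independent modulo $\mathfrak p$. So the function $|h(p_x)|/\|p_x\|$ is constant outside two proper subspaces in every typical local limit. By $(**)$, it has an almost everywhere value on the diffuse lines of each subwindow at $c$.

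Discard finitely many atomic slopes, so that diffuse lines form a large majority at all scales around $c$. The value just found is then an internal majority value, and it agrees at consecutive scales. In the local limit of $c$ it equals $1$. So it equals $1$ in the whole window.

Thus no hyperplane modulo $\mathfrak p$ contains a positive measure of diffuse lines. This property determines the lattice of the norm up to a scalar. For if two lattices are not proportional, then the vectors off a suitable hyperplane for one reduce into a hyperplane for the other.

So all these frames give the same norm, up to a scalar, at every nonstandard prime. Fix the norms given by one frame. For almost every triple $ap_x+bp_y+cp_z=0$ containing a diffuse line, we obtain
$$|a|_v\|p_x\|_v=|b|_v\|p_y\|_v=|c|_v\|p_z\|_v \tag{7}$$
at every nonstandard prime $v$. The three reductions are distinct there.

**Standard places.** At a standard place $v$, take a seminorm for which the diffuse lines are not almost all projectively infinitely close to one point. Being infinitely close to a given point is a property to which $(**)$ applies. So almost no diffuse pair is infinitely close.

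In a typical frame, the standard part of the rescaled seminorm vanishes on a proper subspace. Almost no diffuse line lies in that subspace. By $(*)$, our triple has two diffuse lines. They are not infinitely close, so the third line is outside the subspace too. Hence (7) holds up to finite factors.

By overspill, there is a finite set $S$ of places outside which a positive measure of diffuse pairs have distinct reductions. So the frame norms are suitable outside $S$. We include the archimedean places in $S$.

For $v\in S$, project generically to the projective line. Take a smallest disc containing two thirds of an internal positive-measure set of diffuse lines, and rescale it to have radius one. This gives a suitable seminorm.

**Conclusion.** For each typical triple, overspill shows that (7) is exact at all but finitely many places. By the product formula, the heights $\prod_v\|p_x\|_v$ have one common magnitude. Rescale one archimedean norm so that this magnitude is $1$.

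By finiteness of the class number and Dirichlet's unit theorem, we can rescale the vectors so that all their norms are $\asymp1$, and equal to $1$ outside a finite set of places. Then (7) shows that the coefficient ratios have finite height. They are therefore standard.

So the window is linear, with $X$ the set of diffuse lines. Theorem 4.1 says that its slopes are atomic, a contradiction. ∎

## 6 From grids to curves

Fix a window. The subwindows below are centered at typical good crossings.

**Definition 6.1.** A *sheet* consists of internal sets $X,Y,Z$ of positive finite measure, with injective coordinates in an abelian group. Each set has bounded doubling, and a positive measure of separated triples satisfy $\hat x+\hat y+\hat z=0$. There are two types.

- In a *pencil sheet*, the sets lie in three pencils, and the coordinates come from the group of this cubic.
- In a *plane sheet*, the coordinates are lifts in translates of a rank two progression. Its generators are not proportional, and its map $\pi$ is injective.

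**Theorem 6.2.** *Either the window contains a plane sheet, or the lines of almost every good crossing lie on curves of degree at most three and positive measure.*

### 6.1 Rows

**Claim 6.3.** *Let $E$ be a positive-measure set of good triples, or of triples in a subwindow. Almost every triple of $E$ is the center of a grid contained in $E$ and in its local limit. In the limit, the rows are equally spaced parallel lines.*

*Suppose also that the lines of local limits are partitioned, in finitely many ways, into classes of positive lower density. Then each row can be taken inside one class of each partition.*

*Proof.* At a typical triple, $E$ has positive lower density. By Theorem 5.1 and (D2), boundedly many slopes and classes cover most lines of a large ball. Most lines are also repeated boundedly often in the limit. Choose slopes and classes by pigeonholing, and apply Claim 2.3 to the labels $\lambda_it_i$. Applying this to the triples that are not centers gives the almost-everywhere statement. ∎

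Call a row *determined* if its component and, for reducible cubics, its Möbius map belong to a countable list of internal functions of its central line.

A row in a local limit that lies on a specified pencil or conic is almost surely determined. To see this, intersect its lines with a transversal line of the grid. In the case of a conic, choose this transversal on the conic. This identifies the component with the Riemann sphere. The row lies in a disc met by finitely many lines, so (T6) applies. The same holds for rows on the pencil joining the central line to a fixed line $u$, because these pencils partition the arrangement.

**Claim 6.4.** *Suppose a positive measure of triples are centers of grids with determined rows. For almost every such triple, one of the following holds.*

- *The cubic is one of countably many.*
- *The grid is additive, $u$ is one of countably many, and each lift in (1) is one of countably many internal functions of its line.*

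*For a conic and a pencil, only the two rows on the conic need to be determined.*

*Proof.* Two rows of a grid share either a non-linear component or a singular point. Two rows on a conic also share its singular points. Apply independence to each shared object. ∎

**Lemma 6.5.** *Suppose an irreducible conic or cubic has positive measure in the subwindow at $(c,r)$. Then almost every line there lies on a curve of degree at most three and positive measure. The given curve contains a proportion bounded below of the lines at all larger infinitesimal radii.*

*Proof.* Apply Claim 6.3 to triples whose first line is on the curve. The cubic of each grid contains the curve. So almost every vertex on one line of the curve is on a second. Claim 6.4 gives the first assertion.

Let $\theta(r)$ be the proportion in question, and let $N=N(c,r)$. The lines of the curve have $\Omega(\theta(r)N^2)$ crossings in $B(c,Cr)$. These lie at $O(\theta(Cr)^2N^2)$ vertices, each on at most three lines of the curve. By (T1),
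$$\theta(Cr)\ge c_0\,\theta(r)^{3/4},$$
with standard constants depending only on $c$. So a sufficiently small standard lower bound for $\theta$ is preserved by internal induction. ∎

### 6.2 Sheets

**Claim 6.6.** *Let $I$ be dense in $x_0+Q$, where $Q$ is a rank two progression whose generators, together with $x_0$, are independent. Let $\mathcal N$ be a null set of pairs. For almost no pair $(x,x')\in I^2$ is there $x''\in I$ with both of the following properties:*

- *$(x,x'')\in\mathcal N$;*
- *$x\cap x'$ and $x''\cap x'$ are distinct points of a disc on $x'$ that meets only finitely many lines of $I$.*

*Proof.* Use integer coordinates, with sides $N_1,N_2$ and $N_1N_2\asymp m$. Put $d=x-x'$ and $h=x''-x$. Crossings on $x'$ correspond to real directions from $x'$.

After scaling the box to a square, the angle between $d$ and $d+h$ is $\gtrsim|\det(d,h)|/m$. For almost every pair, an arc of length $\gg1/m$ starting at $d$ contains infinitely many points of $I$. So we may assume $0<|\det(d,h)|\le K$, with $K$ standard.

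Put $\|h\|=\max|h_i|/N_i$. For each $h$ there are $O_K(1/\|h\|)$ such $d$. Those $h$ with $\|h\|\le\eta$ and both coordinates non-zero contribute $O_K(\eta m)$ values of $d$. Those with a zero coordinate contribute $O_K(N_1+N_2)$. For typical $x$, the remaining admissible $h$ form a null set. ∎

It follows that **in a plane sheet of a subwindow, $\pi$ has image in $\mathbb Ce$**. First, each of the three sets has constant slope. If it lies in a pencil, this holds because multiplicities are finite. Otherwise a non-constant slope would make the non-transversal pairs null, and Claim 6.3 would contradict Claim 6.6. Since the three slopes differ, the image of $\pi$ lies in $\mathbb Ce$.

Let a positive-measure set $I$ have a coordinate with bounded doubling, in a group with an internal norm. Call the coordinate *coherent* if, at almost every crossing on a line $x\in I$, there is $\rho'$ with the following properties. Here $\rho$ is the scale of the local limit.

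- For $|h|\lesssim\rho'$, the line $\hat x+h$ is within distance $O(\rho)$ of the crossing. In the limit it is parallel to $x$, with offset additive in $h$.
- Those of these lines that belong to $I$ have positive lower density in the local limit.

Sheets are coherent. For plane sheets this follows from the statement about $\pi$ and (D1). For pencil sheets, the vertex of the pencil is infinitely far away, and its singular members are at distance $\gg\rho$ from a typical crossing. So the group coordinate is affine in the offset at scale $\rho$.

**Claim 6.7.** *If $I$ has finitely many coherent coordinates, the first row in Claim 6.3 can be taken to be an arithmetic progression in each of them, with steps in a fixed countable set.*

*Proof.* Order $2I-2I$ by norm. Suppose infinitely many of its elements have norm at most $r$. By bounded doubling and pigeonholing their translates, almost every point of $I$ has infinitely many neighbors within $2r$.

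Local limits are locally finite. So the elements of $2I-2I$ with norm $\lesssim\rho'$ have finite rank in the ordering, and form a countable set. Only finitely many of them have offset zero.

Restrict to a positive-measure set of triples on which this finite set is fixed. Then partition $I$ into finitely many parts by characters, so that within a part $x-2x'+x''$ is never a non-zero member of it. Equally spaced offsets now imply an arithmetic progression. Apply Claim 6.3 with the classes given by coherence. ∎

Call a subwindow *plain* if no irreducible conic or cubic has positive measure in it, and almost no triple is the center of a grid, as in Claim 6.3, with a non-linear component.

**Lemma 6.8.** *If a plain subwindow contains a sheet, then almost every line lies in a pencil of positive measure or in a plane sheet.*

*Proof.* Almost every line is transversal to one of the sets of the sheet. So it suffices to consider triples $(x,y,z)$ with $x$ in the sheet. Choose their grids by Claim 6.7.

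In the multiplicative case, the cubic is a triangle with two fixed vertices. The row of $y$ lies on a pencil through one of them, so it is determined. It determines the third vertex, and hence the pencil containing $z$. Fixing $y$ and varying $x$ shows that this pencil has positive measure.

In the other cases the grid is additive, with countably many possible $u$. The row of $y$ is again determined. Then (1) puts a positive measure of lines $z$ in the set $-\hat y-\hat X$. This lies in a pencil, or in a translate of the same rank two progression. The roles of $y$ and $z$ are symmetric. ∎

Normalize a subwindow to unit scale. Call two lines of a local limit *companions* if their exact slopes differ by $\ll\rho$. Call the subwindow *stable* if, at almost every crossing, the companions of each line have positive lower density.

**Lemma 6.9.** *A plain stable subwindow contains a sheet.*

*Proof.* Companions of $x$ keep their offsets from $x$, at scale $\rho$, throughout the finite part of the subwindow. There are infinitely many of them, and local limits are locally finite. So the magnitude of $\rho$, and the set of companions, are the same at almost all crossings on $x$. Rows of companions are therefore determined.

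By Claims 6.3 and 6.4, either a triangle carries a positive measure of triples, or a positive measure of triples satisfy $\hat x+\hat y+\hat z=0$ for internal lifts. In the first case (T5) gives a sheet.

In the second case, restrict to sets with bounded doubling. We check that such lifts are coherent. Fix a typical triple and look along $z$. A positive lower density of companions $x',y'$ satisfy
$$\hat x'-\hat x=\hat y-\hat y'=:h.$$
Since $x$ and $y$ are transversal, the first two coordinates of $h$ are $\ll\rho$ and the third is $\lesssim\rho$. Use the norm $|h_3|+M(|h_1|+|h_2|)$, with $M$ a sufficiently small infinite number. This gives coherence at this crossing. Stability transfers it to almost all crossings on $x$.

The proof of Lemma 6.8 now applies. It gives almost every line countably many lifts, each coherent on its piece. Almost every triple containing a line of our three sets satisfies (1) for some choice of these lifts.

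Two coherent lifts $\hat x$ and $\tilde x=\phi(x)\hat x$ have only countably many ratios. Indeed, Claim 6.7 gives $\tilde x+i\tilde u=\phi_i(\hat x+iu)$ for $i=0,1,2$. Taking the second difference gives $\phi_0=\phi_1=\phi_2$. So $\phi(x)u=\tilde u$, and the steps lie in a countable set.

The subwindow is therefore linear. Theorem 4.1 gives a pencil sheet or a plane sheet. ∎

### 6.3 Proof of Theorem 6.2

**An initial scale.** By Theorem 5.1 and saturation, there is an infinite $N_0$ with the following property. Almost all subwindows with $V\asymp N_0$ are stable, and all lines that are parallel in their local limits are companions. Call these subwindows *initial*.

Claim 6.4 applies in them to grids with a non-linear component. By Lemma 6.5 and overspill, that component almost surely has positive measure in the whole window. There are countably many such curves. Hence any subwindow either is plain or contains an irreducible conic or cubic of positive measure.

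Cover the good crossings by initial subwindows with bounded overlap. By Lemmas 6.5, 6.8 and 6.9, for almost every crossing $c'$ and line $x$ of $c'$, one of two things holds. Either $x$ lies on one of the non-linear curves just mentioned, or it lies in a set $S(c',x)$ of positive measure in an initial subwindow. This set is contained in a pencil, or is a non-collinear part of a plane sheet. Choose these sets internally.

**Larger scales.** Fix a typical good crossing $c$. Suppose first that all subwindows at $c$, from the initial one upwards, are plain. Consider two properties of a radius $r$.

- $\Sigma(r)$: the subwindow at $(c,r)$ contains a sheet.
- $\Pi(r)$: for almost every crossing $c'$ in that subwindow, the other lines of $S(c',x)$ meet $x$ at distance $\gg r$.

Property $\Pi$ implies stability, so it implies $\Sigma$ by Lemma 6.9.

Conversely, assume $\Sigma$. By Lemma 6.8 and (D2), a positive proportion of $S(c',x)$ lies in a pencil of positive measure, or in one part of a plane sheet, at scale $r$. Any two lines of such a set meet at distance $\gg r$. If $S(c',x)$ lies in a pencil, this proves $\Pi$.

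Otherwise the intersection contains four points in general position, regarding lines as points. So both sets lie in the same real projective plane. Since $\pi$ is injective with image in $\mathbb Ce$, any two lines of that plane at finite distance meet infinitely far away. This again proves $\Pi$.

Now $\Sigma$ is a countable union of internal conditions, and $\Pi$ is a countable intersection. By saturation, they define an internal set on each interval of infinitesimal dyadic radii. This set contains the initial radius. It is preserved by doubling, because doubling does not change the subwindow. So $\Sigma$ holds at every larger infinitesimal radius.

If some subwindow at $c$ is not plain, Lemma 6.5 applies from that radius on. In both cases, almost all lines lie on curves of positive measure or in plane sheets, at every sufficiently large infinitesimal radius.

Fix a standard $\eta>0$. By saturation, boundedly many curves and sheets, with uniform constants, cover the lines of a proportion $1-\eta$ of the crossings at all these radii. By overspill, the same holds at some non-infinitesimal radius.

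If the window has no plane sheet, this shows that the crossings violating the theorem have arbitrarily small density in suitable balls about $c$. By (D1), they form a null set. ∎

## 7 Proof of Theorem 1.1

If the theorem fails, there is an internal arrangement of $n$ lines, with $n$ infinite, in which almost every crossing lies on a third line and no cubic is conull. We normalize by $m=n$.

### 7.1 Choosing coordinates

Call a set of triples *toric* if there are coordinates and internal functions $\alpha(x),\beta(y),\gamma(z)$ with the following properties.

- After dividing $q_1$ by $\alpha(x)$ and $q_2$ by $\beta(y)$, the lines $x,y,z$ are infinitely close to $q_1=1$, $q_2=1$, $q_1=q_2$.
- $\gamma(z)\sim\beta(y)/\alpha(x)$, and the magnitude of $\gamma$ has no atoms.

**Lemma 7.1.** *Every positive-measure set $E$ of triples of finite multiplicity has a positive-measure subset that is separated in some coordinates or, after reordering, toric.*

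*Proof.* Regard the lines as points, and write $E\subset X\times Y\times Z$. We may assume that multiplicities are bounded, and that no line contains a positive measure of both $X$ and $Y$.

Restrict so that $|E|/(|X||Y|)$ is nearly maximal. Put the average of the uniform measures on $X$ and $Y$ in radial isotropic position [Ba]. This is possible because lines have mass below $2/3$ and points have mass below $1/3$. Every infinitesimal cluster then has mass at most $1/3$.

If $x$ and $y$ were almost always in the same cluster, near-maximality would fail by a factor of three. So we may assume that they have distinct standard parts. Either we are done, or, after reordering, $z$ is infinitely close to $y$.

Consider a four-cycle of pairs $(y,z)$ from $E$. Its largest edge length has the same magnitude as another edge length. Fixing two of its points, and possibly exchanging $y$ and $z$, gives an origin such that $|y-z|\asymp|z|$ on a set of positive measure.

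If this magnitude has an atom, a dilation separates the triples. Otherwise independence gives $|y|\ll|z|$. After restricting and choosing a generic first coordinate, we have $|y_1|\ll|z_1|\ll|x_1|$.

Restrict again so that $|E|/(|Z|\sqrt{|X||Y|})$ is within a factor $1-\eta$ of its supremum over positive-measure subsystems. Let $\ell$ be an affine equation of the line of a random triple. For any other triple, interpolation gives
$$\ell(z)=(1+o(1))\,\ell(y)+(1+o(1))\,z_1\,\frac{\ell(x)}{x_1}.$$
The three terms are almost never all comparable, since independence would then make the magnitude of $z_1$ atomic.

Suppose the left side is negligible on a set of positive measure. Then that set is toric, with
$$\alpha=\ell(x)/x_1,\qquad \beta=\ell(y),\qquad \gamma=-z_1.$$
The dual coordinates are the slope and intercept of $\ell$ restricted to a line.

Otherwise, almost surely, $\ell(z)\sim\ell(y)$ or $\ell(z)/z_1\sim\ell(x)/x_1$. By independence, $E$ splits into countably many blocks. Their parts in $Z$ are disjoint, again because the magnitude of $z_1$ has no atoms.

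Near-maximality now gives one of two alternatives. Either $\ell(x)/x_1$ is $\sim$ a non-zero constant on a proportion $1-2\eta$ of $X$, or $\ell(y)$ is so on that proportion of $Y$. The exceptional points carry a proportion $O(\sqrt\eta)$ of $E$.

One alternative holds for at least half of the lines $\ell$. For small $\eta$, choose four triples of this kind, none exceptional for another. Evaluate their four equations at their four relevant points. After scaling rows and columns, the resulting matrix is infinitely close to $J-I_4$, where $J$ is the all-ones matrix. This is invertible, but our matrix has rank at most three. ∎

### 7.2 Toric triples

**Lemma 7.2.** *The lines of almost every toric triple lie on curves of degree at most three and positive measure.*

*Proof.* Divide the three sets into *fibers* by the integer parts of $\log|\alpha|$, $\log|\beta|$ and $\log|\gamma|$. Divide the torus into corresponding *cells*. By Markov's inequality, for almost every triple:

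- its three fibers have comparable size $m\ll n$, and carry $\gtrsim m^2$ toric triples;
- each bounded enlargement of its cell has $\lesssim m^2$ crossings, of which $\ll m^2$ lie on no third line.

We produce non-additive grids with determined rows. Claim 6.4 then proves the lemma.

Suppose $m$ is finite. Order the lines by logarithmic modulus, and cut each set into consecutive blocks of a large finite size $N$. Only $O(n^2/N^2)$ triples of blocks can contain toric triples. Apply Claim 2.3 in the dense ones, using logarithmic moduli modulo infinitesimals as labels. The rows consist of neighbors of finite rank, so they are determined.

In the coordinates of the center, two consecutive lines of each row meet infinitely near the corresponding vertex of the coordinate triangle. These three vertices are not collinear, so the grid is not additive.

Suppose $m$ is infinite. Rescale the cell. Every line passing near the support of its toric crossings crosses $\gtrsim m$ lines of the fibers in a bounded enlargement. So a neighborhood of this support is a window.

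Almost every line of this window passes, in standard part, through a vertex of the coordinate triangle. Indeed, a line stays a fixed distance from these three pencils in only boundedly many cells, and $m\ll n$.

Almost all toric crossings are good. Otherwise Corollary 3.4 gives an infinitesimal dilate with good crossings, three slopes, and finite total measure. Let $\mu_1,\mu_2,\mu_3$ be the non-atomic parts of its three offset measures. Third lines give $\mu_3=\mu_2(\cdot-a)$ for $\mu_1$-almost every $a$. This is impossible for finite non-zero measures with $\mu_1$ non-atomic.

There is no plane sheet, because the image of $\pi$ would lie in all three coordinate pencils. By Theorem 6.2, the lines lie on curves containing positive proportions of their fibers. Each fiber has countably many such irreducible curves. Claim 6.3 and (T6) give grids with determined rows on them.

If the three curves are pencils, their vertices are infinitely near those of the coordinate triangle. So the grids are again not additive. ∎

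### 7.3 A single cubic

We first show that almost every line lies on a curve of degree at most three and positive measure. Suppose not. The remaining lines almost always cross each other with finite multiplicity, by Beck's bound. Lemmas 7.1 and 7.2, Corollary 3.4 and Theorem 6.2 then produce a plane sheet of positive measure.

One of its parts, $I$, is not contained in a pencil. Every curve meets $I$ in a null set. By Lemma 7.2, the triples through pairs from $I$ are therefore not toric. So a positive measure of these pairs are good in some coordinates.

Claim 6.3 gives each of them a neighbor in $I$ with the same standard part as its first line. Such pairs are null outside bundles. This contradicts Claim 6.6.

So the arrangement lies, up to a null set, on countably many irreducible curves of positive measure. If there is only one, we have a contradiction already. Otherwise consider triples of finite multiplicity. By the grids constructed above, the curves of almost every such triple form a cubic.

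Fix a cubic $\Gamma$ that carries a positive measure of triples. Choose it to have a component of the largest available degree. Let $\gamma$ be another of our curves. It forms part of a cubic together with each component of $\Gamma$. So $\Gamma$ is reducible.

Fix a component $\gamma_i$, and consider its lines that lie in a positive measure of triples on $\Gamma$. A positive-measure subset of them also lies in many triples on one cubic $\Gamma'\supset\gamma_i\cup\gamma$. We claim that $\Gamma$ and $\Gamma'$ have the same singular points on $\gamma_i$.

Otherwise they define two groups of Möbius maps of $\gamma_i$ with trivial intersection. Applying (T5) twice gives a set $A$ of size $\asymp n$ with bounded doubling for both groups. Let $G_1,G_2$ be its two difference sets. Then
$$\sum_{g\in G_1,\ h\in G_2}|g^{-1}A\cap hA|\ \ge\ |A|^3.$$
So $\gtrsim n^2$ distinct maps $gh$ satisfy $|ghA\cap A|\gtrsim n$. This contradicts (T3), and proves the claim.

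There are now three cases.

- If $\Gamma$ contains a conic, its singular points determine the other component. So $\gamma\subset\Gamma$.
- If $\Gamma$ is a triangle, then $\gamma$ is a pencil that meets every side at a vertex. So it is a side.
- If $\Gamma$ consists of three pencils with a common member $u$, then all our curves are pencils containing $u$. Sending $u$ to infinity contradicts Corollary 4.3.

Hence $\Gamma$ is conull. This contradiction proves Theorem 1.1, and with it Theorem 1.2. ∎
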